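# Radon transformation on real spherical spaces: cusp forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a definition of cusp forms, in terms of Radon transforms, for every reductive symmetric space and more generally for every unimodular real spherical space $Z$. Integrals over horospheres diverge in general on Schwartz functions. We show that after composition with an explicit invariant differential operator they extend continuously to all smooth vectors of $L^2(Z)$. The common kernel of the extensions is exactly the discrete part. For symmetric spaces we also determine the kernel for each parabolic subgroup separately. This extends Harish-Chandra's theorem on cusp forms and answers a question of Flensted-Jensen and Kuit.

## Introduction

Let $G$ be a real reductive group with compact center. A Schwartz function $\phi$ on $G$ is a cusp form if $\int_N\phi(g_1ng_2)\,dn=0$ for all $g_1,g_2\in G$ and the unipotent radical $N$ of every proper parabolic subgroup. Harish-Chandra [HC] showed that these integrals converge, and proved the following theorem.

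*A Schwartz function is a cusp form if and only if it lies in the closed span of the discrete series in $L^2(G)$.*

Now let $G/H$ be a reductive symmetric space, with involution $\sigma$ and a commuting Cartan involution $\theta$. For a $\sigma\theta$-stable parabolic subgroup $P=LN$, Kuit [Ku] studied the Radon transform
$$\mathcal R_P\phi(g)=\int_N\phi(gnH)\,dn .$$
He proved support theorems, and hence injectivity, for rapidly decreasing functions. He also showed that the horospherical transform has a kernel on the $L^p$-Schwartz spaces, $p<1$, when discrete series exist (see also [Kr]). On the $L^2$-Schwartz space the integrals diverge in general.

Following a proposal of Flensted-Jensen, smaller unipotent orbits were used to define cusp forms for hyperbolic spaces [AFS] and for spaces of split rank one [BK]. These cusp forms belong to the discrete part but need not exhaust it [AFS, BKS]. Flensted-Jensen and Kuit [FK] treated two spaces of split rank two and showed that the cuspidal integrals diverge on $\mathrm{SL}(3,\mathbb H)/\mathrm{Sp}(1,2)$. They asked whether a useful definition of cusp forms is possible in higher rank.

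In this article we give such a definition, for all unimodular real spherical spaces $Z$ of algebraic groups. To each nonzero face of the compression cone we attach a rational element $X$ of its relative interior. Let $P=LN$ be the parabolic subgroup defined by $Y=-X$. For base points $w$ in the open orbits of a minimal parabolic subgroup we put
$$\mathcal R\phi(g)=\int_{N/N_w}\phi(gn\cdot w)\,dn .$$
For symmetric spaces these are the transforms of [Ku]. Let $D$ be the invariant differential operator defined by the element of the center of $U(\mathfrak l)$ whose symbol, up to a constant and the usual $\rho$-shift, is
$$\prod_{Y'\in WY\setminus\{Y\}}\ \prod_{k=1-m}^{2m}\big(\langle\Lambda,Y-Y'\rangle+k\big).$$
Here $W$ is the complex Weyl group, $Y$ is suitably scaled, and $m=1+\operatorname{tr}(\operatorname{ad}Y|_{\mathfrak n})$.

**Cusp Form Theorem.** *Each operator $D\mathcal R$ extends from $C_c^\infty(Z)$ to a continuous map $\mathcal H:L^2(Z)^\infty\to C^\infty(G)$. A function $\phi\in L^2(Z)^\infty$ belongs to the discrete part of $L^2(Z)$ if and only if $\mathcal H\phi=0$ for all faces and all base points.*

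The space $L^2(Z)^\infty$ of smooth vectors contains the Harish-Chandra Schwartz space. No restriction on the rank is needed, and no discrete series is exceptional. The extension is a principal value integral: $\mathcal H\phi$ is the limit of $D\mathcal R(\theta_n\phi)$ for any cut-off functions $\theta_n\to1$ with uniformly bounded derivatives. We do not claim absolute convergence, which is false by [FK].

For symmetric spaces we prove more (Theorem 4.1). The transforms attached to $P$ take values in $L^2$, and their common kernel is the orthocomplement of the series contributed by $P$. On integrable smooth vectors the unregularized transforms of [Ku] have the same kernel.

Correcting a Radon transform by a differential operator is an idea of Andersen and Flensted-Jensen [AF] for hyperbolic spaces; see [BK] for split rank one. Our $D$ resembles the polynomials in the functional equations of Vogan and Wallach [VW]. The main new ingredient is an estimate for averaged vectors that is uniform over unitary representations (Proposition 2.2). We rely on the constant term theory of [DKS, DKKS] and on the integrality theorem of [KKOS]. Section 5 adapts the orbit asymptotics of [KKOS, KuS] to non-minimal parabolic subgroups, and uses generic covectors in the manner of Knop [Kn].

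Section 1 collects the results that we quote, and Section 2 proves the estimate. In Section 3 we extend the Radon transforms and reduce the study of their kernels to boundary degenerations. Section 4 treats symmetric spaces, including the Cusp Form Theorem for them. The general case follows in Sections 5 and 6.

## 1. Notation and preliminaries

### 1.1. Real spherical spaces

Let $\mathbf G$ be a connected reductive group over $\mathbb R$ and $\mathbf H$ an algebraic subgroup over $\mathbb R$. Put $G=\mathbf G(\mathbb R)$ and $Z=(\mathbf G/\mathbf H)(\mathbb R)$. Then $Z$ is a finite union of $G$-orbits, and results for a single orbit follow by extending functions by zero. We assume that $Z$ carries an invariant measure and that a minimal parabolic subgroup $P_0=MAN_0$ has an open orbit.

We write $G_z$ and $\mathfrak h_z$ for the stabilizer of $z$ and its Lie algebra. Let $\langle\cdot,\cdot\rangle$ be the trace form of a faithful representation of $\mathbf G$ defined over $\mathbb R$. The following facts are in [DKKS] and [DKS].

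There are a parabolic subgroup $Q=L_QU\supseteq P_0$, with $MA\subseteq L_Q$, and a set $\mathcal W\subset Z$ with one point in each open $P_0$-orbit, such that
$$\mathfrak q+\mathfrak h_w=\mathfrak g,\qquad \mathfrak q\cap\mathfrak h_w=\mathfrak l_H\subseteq\mathfrak l_Q\qquad(w\in\mathcal W).\tag{1.1}$$
The algebra $\mathfrak l_H$ does not depend on $w$. The orbit $\mathbf Q\cdot w$ is isomorphic over $\mathbb R$ to $\mathbf U\times\mathbf L_Q\cdot w$, and the real points of $\mathbf L_Q\cdot w$ form the set $MA\cdot\mathcal W$.

Let $\mathfrak a_Z$ be the orthocomplement of $\mathfrak a\cap\mathfrak l_H$ in $\mathfrak a$. It is central in $\mathfrak l_Q$ and orthogonal to $\mathfrak l_H$. By unimodularity it contains the half sum $\rho$ of the roots in $\mathfrak u$. Unimodularity also implies that $Z$ is quasi-affine, so orbits of unipotent subgroups are closed.

Let $S$ be the set of spherical roots and $\mathfrak a_Z^-$ the compression cone. For $I\subseteq S$, let $\mathfrak a_I$ be the common kernel of $I$, and let $\mathfrak a_I^{--}$ be the relative interior of $\mathfrak a_I\cap\mathfrak a_Z^-$. There is a compact set $\Omega\subset G$ with
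$$Z=\Omega\exp(\mathfrak a_Z^-)\cdot\mathcal W.\tag{1.2}$$
Let $\varepsilon(z)$ be a generator of the top exterior power of $\mathfrak h_z$, depending equivariantly on $z$ up to sign. Then $\|\varepsilon(\omega\exp(x)w)\|\asymp e^{-2\rho(x)}$ for $\omega\in\Omega$ and $x\in\mathfrak a_Z^-$.

The boundary degeneration $Z_I=(\mathbf G/\mathbf H_I)(\mathbb R)$ is again unimodular and real spherical, and $Z_S=Z$. It has the same $Q$, $\mathfrak l_H$ and $\mathfrak a_Z$, it has spherical roots $I$, and it has base points $w_I$ for $w\in\mathcal W$. Moreover,
$$\mathfrak h_{w_I}=\lim_{t\to\infty}\operatorname{Ad}(\exp tX)\mathfrak h_w\qquad(X\in\mathfrak a_I^{--}).$$
The group $A_I=\exp\mathfrak a_I$ acts freely and properly on $Z_I$ from the right, with $w_I\cdot a=a\cdot w_I$.

### 1.2. Representations

Let $\mathfrak t$ be a Cartan subalgebra of $\mathfrak m$. The form $\langle\cdot,\cdot\rangle$ is positive definite on $\mathfrak j=i\mathfrak t\oplus\mathfrak a$. Let $W$ be the Weyl group of $\mathfrak j_{\mathbb C}$. We view infinitesimal characters as elements $\Lambda\in\mathfrak j_{\mathbb C}$ modulo $W$.

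For $T\in\mathfrak a$, let $P_T=L_TN_T$ be the parabolic subgroup whose nilradical is the sum of the positive eigenspaces of $\operatorname{ad}T$. Put $\rho_T=\frac12\operatorname{tr}(\operatorname{ad}T|_{\mathfrak n_T})$.

We write $\|\cdot\|_k$ for the Sobolev norms of a unitary representation. Let $\pi$ be irreducible and unitary. Applying generators of $\mathcal Z(\mathfrak g)$ gives
$$(1+|\Lambda|)^n\|v\|_k\le C\|v\|_{k'},\tag{1.3}$$
with $C$ and $k'$ independent of $\pi$.

By Casselman's theorem [W], $\pi^\infty$ is a quotient of some $\operatorname{Ind}_{P_0}^G(\tau\otimes e^\mu)$. Thus $\Lambda=\Lambda_\tau+\mu$ with $\Lambda_\tau\in i\mathfrak t$ and $\mu\in\mathfrak a_{\mathbb C}$. Unitarity gives
$$\Lambda_\tau-\bar\mu\in W\Lambda.\tag{1.4}$$

### 1.3. Constant terms

Write $L^2(Z)=\int^\oplus\pi\otimes\mathcal M_\pi\,d\pi$. Here $\mathcal M_\pi$ is a finite dimensional space of $G$-maps $\eta:\pi^\infty\to C^\infty(Z)$. Smooth vectors are given pointwise by the corresponding integrals of functions $\eta(v)$ [Be].

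We say that a $G$-map $\xi:\pi^\infty\to C^\infty(Z_I)$ has *exponent* $\lambda\in\mathfrak a_I$ if
$$\xi(v)(z\cdot\exp x)=e^{\rho(x)+i\langle\lambda,x\rangle}\xi(v)(z)\qquad(x\in\mathfrak a_I).$$
We use the following results. They apply equally with $Z_I$ in place of $Z$.

**(P1)** [DKS, DKKS] For almost every $\pi$ and every $\eta\in\mathcal M_\pi$ there is a constant term $\eta^I:\pi^\infty\to C^\infty(Z_I)$ with
$$e^{-t\rho(X)}\big(\eta(v)(\exp(tX)w)-\eta^I(v)(\exp(tX)w_I)\big)\to0\qquad(X\in\mathfrak a_I^{--},\ t\to\infty).$$
It is a finite sum of maps having exponents. Each exponent is the orthogonal projection to $\mathfrak a_I$ of an element of $-W\operatorname{Im}\Lambda$.

**(P2)** [DKKS] The maps $\eta\mapsto\eta^I$ define a bounded $G$-operator $\mathcal C_I:L^2(Z)\to L^2(Z_I)$, dual to the Bernstein morphism. We have $\mathcal C_S=1$. For $J\subseteq I$ we have $\mathcal C_J=\mathcal C_J^I\mathcal C_I$, where $\mathcal C_J^I$ is the corresponding operator for $Z_I$.

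**(P3)** [DKS, DKKS] The common kernel of the $\mathcal C_J^I$ with $J\subsetneq I$ is the twisted discrete spectrum $L^2(Z_I)_{\rm td}$. Its constituents are square integrable modulo $A_I$. If $\mathfrak a_S=0$, then $L^2(Z)_{\rm td}$ is the discrete part $L^2(Z)_{\rm disc}$. Otherwise $L^2(Z)_{\rm disc}=0$. The Plancherel measure of $Z$ is carried by the twisted discrete series of the spaces $Z_I$.

**(P4)** [KKOS, Theorem 1.1] There is an integer $n$ such that $n\operatorname{Re}\langle\Lambda,\alpha^\vee\rangle\in\mathbb Z$ for all roots $\alpha$ and all twisted discrete series of the spaces $Z_I$.

**Lemma 1.1.**

(i) *There are $C,k$ with $e^{-\rho(x)}|F(\exp(x)w)|\le C\|F\|_k$ for all $F\in L^2(Z)^\infty$, $x\in\mathfrak a_Z$ and $w\in\mathcal W$.*

(ii) *Let $\xi$ be a constituent of $L^2(Z_I)_{\rm td}$. Write $z=\omega\exp(x)w_I$ as in (1.2) for $Z_I$. Then $\|\varepsilon(z)\|^{1/2}|\xi(v)(z)|$ is bounded, and it tends to $0$ as $x\to\infty$ modulo $\mathfrak a_I$.*

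*Proof.* The map $pw\mapsto p\exp(x)w$ of the open $P_0$-orbit is well defined and $P_0$-equivariant. It multiplies the measure by $e^{-2\rho(x)}$. Now (i) is the Sobolev inequality on a fixed neighborhood of $w$.

For (ii), apply the same inequality modulo $A_I$ to the vectors $\pi(\omega)^{-1}v$, which form a compact set. The translated neighborhoods eventually leave every compact subset of the open orbit modulo $A_I$, so the local $L^2$-norms tend to $0$. ∎

## 2. An estimate for unitary representations

No homogeneous space occurs in this section. Fix $0\ne Y\in\mathfrak a$ such that $\operatorname{ad}Y$ has integer eigenvalues. Write $P=LN$ for $P_Y$, and put
$$a_t=\exp(tY),\qquad m=2\rho_Y+1,\qquad\tilde Y=Y-\rho_Y\in U(\mathfrak g).$$

### 2.1. The regularizing operator

Through the Harish-Chandra isomorphism,
$$q(x)=\prod_{Y'\in WY}(x-\langle\Lambda,Y'\rangle)$$
is a polynomial with coefficients in $\mathcal Z(\mathfrak g)$. Define
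$$r(x)=\prod_{k=0}^{m-1}q(x-k),\qquad d(x)=\prod_{k=1}^{2m}q(x+k),\qquad b=d(\tilde Y)\,r'(\tilde Y),$$
where $r'=dr/dx$. The element $b$ commutes with $L$. A subscript $\Lambda$ denotes specialization of the coefficients. Let $U(\mathfrak n)_{\ge k}$ be the sum of the eigenspaces of $\operatorname{ad}Y$ in $U(\mathfrak n)$ with eigenvalue at least $k$.

**Lemma 2.1.**

(i) *$r(\tilde Y)\in U(\mathfrak n)_{\ge m}U(\mathfrak g)$.*

(ii) *$b\in\beta+\mathfrak nU(\mathfrak g)$, where $\beta\in\mathcal Z(\mathfrak l)$ acts on $\mathfrak l$-modules of infinitesimal character $\Lambda+\rho_P$ by a nonzero constant times*
$$\prod_{Y'\in WY\setminus\{Y\}}\ \prod_{k=1-m}^{2m}\big(\langle\Lambda,Y-Y'\rangle+k\big).\tag{2.1}$$

(iii) *If $\Lambda$ belongs to a unitary representation, then the set of roots of $q_\Lambda$ is stable under $\kappa\mapsto-\bar\kappa$.*

*Proof.* Reduction modulo $\mathfrak nU(\mathfrak g)$ is a homomorphism $\mathcal Z(\mathfrak g)[Y]\to\mathcal Z(\mathfrak l)$. After the $\rho_P$-shift it substitutes $\langle\Lambda,Y\rangle$ for $\tilde Y$. Hence $q(\tilde Y)\in\mathfrak nU(\mathfrak g)$, as in [CO], and (ii) follows by substitution.

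If $u\in U(\mathfrak n)$ has weight $k$, then $q(\tilde Y-k)u=u\,q(\tilde Y)$. So $q(\tilde Y-k)$ maps $U(\mathfrak n)_{\ge k}U(\mathfrak g)$ into $U(\mathfrak n)_{\ge k+1}U(\mathfrak g)$. This proves (i).

The involution $-\theta$ of $\mathfrak j$ normalizes $W$ and fixes $Y$, so it preserves $WY$. Since $\langle\Lambda_\tau-\bar\mu,Y'\rangle=-\overline{\langle\Lambda,-\theta Y'\rangle}$, assertion (iii) follows from (1.4). ∎

### 2.2. Averaged vectors

For $\chi\in C_c^\infty(G)$ put $\check\chi(g)=\chi(g^{-1})$. For a unitary representation $\pi$ define
$$\mathcal A_tv=e^{t\rho_Y}\pi(\check\chi)\pi(a_{-t})v\qquad(t\ge0).$$
The trivial bound is $\|\mathcal A_tv\|_k\le Ce^{t\rho_Y}\|v\|$.

Call an irreducible $\pi$ *$Y$-integral* if $\operatorname{Re}\langle\Lambda,Y'\rangle\in\mathbb Z$ for all $Y'\in WY$. Let $\kappa_j$ be the roots of $r_\Lambda$, listed with multiplicity. For $v\in\pi^\infty$ put
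$$v_j=\prod_{i\ne j}(\tilde Y-\kappa_i)v .$$

**Proposition 2.2.** *Let $\pi$ be irreducible, unitary and $Y$-integral. If $\operatorname{Re}\kappa_j=0$, then $c_j(v)=\lim_{t\to\infty}e^{\kappa_jt}\mathcal A_tv_j$ exists in $\pi^\infty$, and*
$$\|c_j(v)\|_k\le C\|v\|_{k'},\qquad\big\|\mathcal A_tbv_j-(d_\Lambda r'_\Lambda)(\kappa_j)\,e^{-\kappa_jt}c_j(v)\big\|_k\le Ce^{-t}\|v\|_{k'}.\tag{2.2}$$
*Moreover,*
$$\Big\|\mathcal A_tbv-\sum_{\operatorname{Re}\kappa_j=0}d_\Lambda(\kappa_j)\,e^{-\kappa_jt}c_j(v)\Big\|_k\le Ce^{-t/2}\|v\|_{k'}.\tag{2.3}$$
*The constants $C,k'$ are independent of $\pi$. For $\chi$ supported in a fixed compact set, $C$ is bounded by finitely many derivatives of $\chi$.*

*Proof.* Derivatives of $\mathcal A_tv$ fall on $\chi$, so we may take $k=0$. By (1.3), factors of polynomial growth in $\Lambda$ are harmless. We write $O(f(t))$ for a vector of norm at most $Cf(t)\|v\|_{k'}$.

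If $u\in U(\mathfrak n)$ has weight $k\ge m$, then
$$\mathcal A_tuv=e^{t(\rho_Y-k)}\pi(\check\chi)\pi(u)\pi(a_{-t})v,$$
and $\pi(\check\chi)\pi(u)$ is bounded. Lemma 2.1(i) therefore gives
$$\mathcal A_t\,r(\tilde Y)v=O(e^{-t}).\tag{2.4}$$
Put $F_j(t)=\mathcal A_tv_j$. Since $\frac d{dt}\mathcal A_t=-\mathcal A_t\tilde Y$ and $(\tilde Y-\kappa_j)v_j=r(\tilde Y)v$, we obtain
$$F_j'+\kappa_jF_j=O(e^{-t}).$$
The number $\operatorname{Re}\kappa_j$ is an integer. We distinguish four cases.

1. If $\operatorname{Re}\kappa_j\ge1$, integration from $0$ gives $F_j=O((1+t)e^{-t})$.
2. If $\operatorname{Re}\kappa_j=0$, then $e^{\kappa_jt}F_j$ converges to a vector $c_j(v)=O(1)$, with error $O(e^{-t})$.
3. If $\operatorname{Re}\kappa_j<-\rho_Y$, the trivial bound gives $e^{\kappa_jt}F_j\to0$. Integration from $\infty$ gives $F_j=O(e^{-t})$.
4. If $-\rho_Y\le\operatorname{Re}\kappa_j\le-1$, write $\kappa_j=\kappa+k$ with $q_\Lambda(\kappa)=0$ and $0\le k<m$. By Lemma 2.1(iii), $-\bar\kappa$ is a root of $q_\Lambda$. The difference $-\bar\kappa-\kappa_j=k-2\operatorname{Re}\kappa_j$ is an integer between $1$ and $2m$. Hence $d_\Lambda(\kappa_j)=0$.

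For any polynomial $p$, the vector $p(\tilde Y)v_j-p(\kappa_j)v_j$ equals $r(\tilde Y)$ applied to a polynomial in $\tilde Y$ applied to $v$. Taking $p=d_\Lambda r'_\Lambda$ and using (2.4) gives (2.2).

Finally, $r'(\tilde Y)v=\sum_jv_j$. Taking $p=d_\Lambda$ gives
$$\mathcal A_tbv=\sum_jd_\Lambda(\kappa_j)F_j+O(e^{-t}),$$
and (2.3) follows from the four cases. ∎

The factor $r'$ removes the small denominators between nearby roots. The factor $d$ removes the growing terms that non-tempered representations produce.

The construction is measurable in $\pi$. So in every unitary representation whose constituents are almost all $Y$-integral, we have
$$\sup_{t\ge0}\|\mathcal A_tbv\|_k\le C\|v\|_{k'}.\tag{2.5}$$

## 3. Radon transformation on a real spherical space

### 3.1. Radon transforms

Let $I\subseteq S$ with $\mathfrak a_I\ne0$. Choose a rational $X\in\mathfrak a_I^{--}$ with the same centralizer as $\mathfrak a_I$, and put $Y=-X$.

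By (P3) and (P4), we can scale $X$ so that $\operatorname{ad}Y$ has integer eigenvalues and almost all constituents of $L^2(Z)$ and $L^2(Z_I)$ are $Y$-integral. Here we use that $\operatorname{Re}\Lambda$ vanishes on the split center of $\mathfrak g$. We keep the notation of Section 2.

For $w\in\mathcal W$ and $\phi\in C_c^\infty(Z)$ define
$$\mathcal R_w\phi(g)=\int_{N/N_w}\phi(gn\cdot w)\,dn,\qquad\mathcal H_w\phi(g)=\mathcal R_w\big(b\,(g^{-1}\cdot\phi)\big)(e).$$
The functional $\phi\mapsto\mathcal R_w\phi(e)$ is $N$-invariant, so $b$ may be replaced by $\beta$. Thus $\mathcal H_w=D\mathcal R_w$, where $D$ is the left invariant differential operator given by the transpose of $\beta$. Since $b$ commutes with $L$, we have $\mathcal H_w\phi=\mathcal R_w(b\phi)$ on $L$.

With the same $X$ we obtain transforms $\mathcal H_{w_I}$ on $Z_I$.

### 3.2. Extension of the Radon transforms

For $\chi\in C_c^\infty(\bar NP)$ put
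$$E_t(\chi,\phi)=e^{-t\rho(X)}(\mathcal A_t\phi)(\exp(tX)w)=e^{t(\rho_Y+\rho(Y))}\int_G\chi(g)\,\phi(a_tga_{-t}\cdot w)\,dg.$$
Let $\Delta(l)=|\det\operatorname{Ad}(l)|_{\mathfrak n}|$, so that $dg=\Delta(l)\,d\bar n\,dl\,dn$ on $\bar NLN$. Put
$$\chi_L(l)=\Delta(l)\int_{\bar N}\int_{N_{w_I}}\chi(\bar nlu)\,du\,d\bar n .$$
Every element of $C_c^\infty(L)$ has this form.

**Lemma 3.1.** *With a suitable normalization of the measure on $N/N_w$,*
$$\lim_{t\to\infty}E_t(\chi,\phi)=\int_L\chi_L(l)\,\mathcal R_w\phi(l)\,dl\qquad(\phi\in C_c^\infty(Z)).$$

*Proof.* Write $g=\bar nln$ and replace $n$ by $a_{-t}na_t$. This produces a factor $e^{-2t\rho_Y}$. The integral over $N$ becomes
$$\int_{N/N_w}\phi(a_t\bar na_{-t}\,l\,n\cdot w)\int_{N_w}\chi(\bar nl\,a_{-t}nn'a_t)\,dn'\,dn .$$
Since $N\cdot w$ is closed, $n$ may be confined to a compact set. Then $a_t\bar na_{-t}\to e$ and $a_{-t}na_t\to e$ uniformly.

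The spaces $\operatorname{Ad}(a_{-t})(\mathfrak n\cap\mathfrak h_w)$ converge to $\mathfrak n\cap\mathfrak h_{w_I}$. Let $\vartheta$ be the trace of $\operatorname{ad}Y$ on this limit. Then $e^{-t\vartheta}$ times the inner integral converges to a positive constant times $\int_{N_{w_I}}\chi(\bar nlu)\,du$.

It remains to check that $\vartheta=\rho_Y-\rho(Y)$. By (1.1), $\mathfrak h_{w_I}\simeq\mathfrak l_H\oplus\mathfrak g/\mathfrak q$ as an $\operatorname{ad}Y$-module, and $Y$ centralizes $\mathfrak l_Q$. Hence $\vartheta$ is the sum of $|\alpha(Y)|$ over the roots $\alpha$ of $\mathfrak u$ with $\alpha(Y)<0$, counted with multiplicity. This sum equals $\rho_Y-\rho(Y)$. ∎

We normalize the measures on $N/N_w$ and on $N/N_{w_I}$ in this way.

**Theorem 3.2.** *The map $\mathcal H_w$ extends uniquely to a continuous $G$-map $L^2(Z)^\infty\to C^\infty(G)$. For $\phi\in L^2(Z)^\infty$,*
$$\lim_{t\to\infty}E_t(\chi,b\phi)=\int_L\chi_L(l)\,\mathcal H_w\phi(l)\,dl.\tag{3.1}$$

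*Proof.* By Lemma 1.1(i) and (2.5), $|E_t(\chi,b\phi)|\le C\|\phi\|_k$ uniformly in $t$. For $\phi\in C_c^\infty(Z)$, Lemma 3.1 then gives
$$\Big|\int_L\chi_L\,\mathcal H_w\phi\Big|\le C\|\phi\|_k .$$
The constant involves only derivatives of $\chi_L$ up to some order $j$.

By an elliptic parametrix, the Dirac measure on $L$ is a finite sum of $U(\mathfrak l)$-derivatives of functions in $C_c^j(L)$. Moving these derivatives onto $\phi$ gives $|\mathcal H_w\phi(e)|\le C\|\phi\|_{k'}$. Equivariance gives the corresponding bounds for all derivatives, locally uniformly on $G$.

The space $C_c^\infty(Z)$ is dense in $L^2(Z)^\infty$, so the extension exists. Formula (3.1) follows by equicontinuity. ∎

### 3.3. Relation with the constant term

**Proposition 3.3.** *On $L^2(Z)^\infty$ we have $\mathcal H_w=\mathcal H_{w_I}\circ\mathcal C_I$.*

*Proof.* It suffices to treat $\phi=\int_\Sigma\eta_\pi(v_\pi)\,d\pi$. By (2.3) and Lemma 1.1(i),
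$$E_t(\chi,b\phi)=\int_\Sigma\sum_{\operatorname{Re}\kappa_j=0}d_\Lambda(\kappa_j)\,e^{-\kappa_jt}e^{-t\rho(X)}\,\eta_\pi(c_j(v_\pi))(\exp(tX)w)\,d\pi+o(1).$$
The same formula holds for $\mathcal C_I\phi$ on $Z_I$, with $\eta^I_\pi$ and $w_I$ in place of $\eta_\pi$ and $w$.

By (P1), the difference of the two integrands tends to $0$ for almost every $\pi$. In particular it is bounded in $t$. By exhaustion and continuity we may assume that $\Sigma$ has finite measure and that this bound is uniform on $\Sigma$. Dominated convergence and (3.1) give the identity on $L$, and equivariance gives it on $G$. ∎

### 3.4. A criterion for injectivity

As a representation of $G\times A_I$, the space $L^2(Z_I)$ is a direct integral of triples $(\pi,\xi,\lambda)$, where $\xi$ has exponent $\lambda$. Since $A_I$ acts freely and properly, $\lambda$ almost surely avoids any given Lebesgue null set.

Put $\kappa=i\langle\lambda,X\rangle$. We call a triple *visible* if the following two conditions hold.

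**(a)** The number $\kappa$ is a simple root of $q_\Lambda$, and no other root has the same imaginary part.

**(b)** There are an $\bar N$-fixed distribution vector $\delta\in\pi^{-\infty}$ with $\tilde Y\delta=\kappa\delta$, a function $\chi\in C_c^\infty(\bar NP)$ and a point $w\in\mathcal W$ such that $\xi(\pi(\check\chi)\delta)(w_I)\ne0$.

**Proposition 3.4.** *Let $\mathcal V\subseteq L^2(Z_I)$ be a closed $G\times A_I$-invariant subspace whose constituents are almost all visible. Then the maps $\mathcal H_{w_I}$, $w\in\mathcal W$, have no common kernel in $\mathcal V^\infty$.*

*Proof.* First consider one visible triple. By (a), $\kappa=\kappa_j$ is a simple root of $r_\Lambda$, and $(d_\Lambda r'_\Lambda)(\kappa)\ne0$.

Take $v=\pi(\psi)\delta$ with $\psi\in C_c^\infty(NL\bar N)$. In $\pi^{-\infty}$ we have
$$e^{t(\rho_Y+\kappa)}\pi(a_{-t})v=\int\psi(nl\bar n)\,\pi(a_{-t}na_t)\pi(l)\delta\;d(nl\bar n)\ \longrightarrow\ \delta':=\int\psi(nl\bar n)\,\pi(l)\delta\;d(nl\bar n).$$
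Hence $e^{\kappa t}\mathcal A_tv\to\pi(\check\chi)\delta'$ in $\pi^\infty$.

The vector $\tilde Yv$ has the same form as $v$. So the $t$-derivative of $e^{\kappa t}\mathcal A_tv$ also converges, necessarily to $0$. This means that replacing $v$ by $\tilde Yv$ multiplies the limit by $\kappa$. Therefore
$$c_j(v)=r'_\Lambda(\kappa)\,\pi(\check\chi)\delta' .$$
For $\psi$ close to the Dirac measure, (b) gives $\xi(c_j(v))(w_I)\ne0$.

Now let $\mathcal K$ be the $L^2$-closure of the common kernel in $\mathcal V^\infty$. It is $G$-invariant. It is also $A_I$-invariant, because $\mathcal H_{w_I}$ intertwines right translation by $a\in A_I$ with a multiple of right translation by $a$ on $G$. Convolution with test functions shows that every smooth vector of $\mathcal K$ lies in the common kernel.

Suppose $\mathcal K\ne0$. Choose a measurable family $(\pi_s,\xi_s,\lambda_s)$ of its constituents, over a set $\Sigma$ of finite positive measure. The vector $c_j(v)$ is continuous in $\chi$ and $v$. By separability we can therefore shrink $\Sigma$ and find one $\chi$, one $w$ and a measurable section $v_s$ such that
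$$h(s)=(d_\Lambda r'_\Lambda)(\kappa_j)\,\xi_s(c_j(v_s))(w_I)\ne0\qquad(s\in\Sigma).$$
Here $j=j(s)$ is the index with $\kappa_j=i\langle\lambda_s,X\rangle$. Shrinking again, we may assume that $h$, $\Lambda$ and each Sobolev norm of $v_s$ are bounded on $\Sigma$.

Then $F=\int_\Sigma\overline{h(s)}\,\xi_s((v_s)_j)\,ds$ lies in $\mathcal K^\infty$. In $E_t(\chi,bF)$, the factor $e^{-\kappa_jt}$ from (2.2) cancels the factor $e^{it\langle\lambda_s,X\rangle}$ from the exponent. Thus
$$E_t(\chi,bF)\to\int_\Sigma|h|^2\,ds>0 .$$
This contradicts (3.1). ∎

## 4. Reductive symmetric spaces

In this section $\mathbf H$ is open in the fixed point group of an involution $\sigma$. We take the trace form $\sigma$-invariant. Then $\mathfrak a_Z=\mathfrak a_{\mathfrak q}$, and the groups $P=P_Y$ are the $\sigma\theta$-stable parabolic subgroups containing $P_0$. The stabilizers $N_w$ are trivial.

Put $Z_L=L\cdot\mathcal W$. Then $N\times Z_L\to Z$ is a diffeomorphism onto an open set of full measure, and we write the invariant measure as $dn\,dy$. Moreover,
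$$Z_I=G\times_{\bar P}Z_L,\qquad Z_L=Z'\times A_I,$$
where $Z'$ is a finite union of symmetric spaces for the subgroup of $L$ with Lie algebra $\mathfrak l\cap\mathfrak a_I^\perp$. See [DKKS].

We collect the transforms for the various base points into
$$\mathcal R_P\phi(g,y)=\int_N\phi(gny)\,dn\qquad(y\in Z_L),$$
and we write $\mathcal H_P=D\mathcal R_P$. These are functions on the space of horospheres $G\times_PZ_L$. Its $L^2$-norm is given by integration over $K\times Z_L$, with $K$ maximal compact in $G$.

**Theorem 4.1.**

(i) *$\mathcal H_P$ maps $L^2(Z)^\infty$ continuously into $L^2(G\times_PZ_L)$.*

(ii) *For $\phi\in L^2(Z)^\infty$, we have $\mathcal H_P\phi=0$ if and only if $\mathcal C_I\phi=0$.*

(iii) *For $\phi\in L^1(Z)^\infty$, we have $\mathcal R_P\phi=0$ if and only if $\mathcal C_I\phi=0$.*

*Proof.* (i) Take $\chi(\bar nln)=\chi_1(\bar n)\chi_2(l)\chi_3(n)$ with $\int\chi_1=1$ and $\chi_3\neq0$, and let $\phi\in C_c^\infty(Z)$. The computation of Lemma 3.1 gives
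$$e^{t\rho_Y}(\mathcal A_tb\phi)(na_{-t}y)\ \longrightarrow\ \chi_3(n^{-1})\int_L\chi_2(l)\Delta(l)\,\mathcal H_P\phi(l,y)\,dl .$$
The left-hand side has norm $\|\mathcal A_tb\phi\|$ in $L^2(dn\,dy)$. By Fatou's lemma and (2.5), the integral over $L$ has norm at most $C\|\phi\|_k$ in $L^2(Z_L)$. Remove $\chi_2$ by a parametrix as in Theorem 3.2. Then apply the result to the $K$-translates of $\phi$ and integrate over $K$.

(ii) By Propositions 3.3 and 3.4, it suffices to show that almost every constituent of
$$L^2(Z_I)=\operatorname{Ind}_{\bar P}^G\big(L^2(Z')\otimes L^2(A_I)\big)$$
is visible.

Its infinitesimal character is $\Lambda=\Lambda'-i\lambda$. Here $\Lambda'\perp\mathfrak a_I$ comes from $L^2(Z')$, and $\lambda$ varies independently with Lebesgue measure. Thus $\kappa=\langle\Lambda,Y\rangle$. For $Y'\in WY\setminus\{Y\}$ we have $\langle Y,Y-Y'\rangle>0$. So $\operatorname{Im}\langle\Lambda,Y-Y'\rangle$ is a non-constant affine function of $\lambda$, and (a) holds almost everywhere.

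For (b), choose $w$ with $\xi(\cdot)(w_I)\ne0$, and define $\delta\in\pi^{-\infty}$ by $(v,\delta)=\xi(v)(w_I)$. Since $\bar N$ fixes $w_I$, it fixes $\delta$. The exponent of $\xi$ and the equality $\rho(Y)=\rho_Y$ give $\tilde Y\delta=\kappa\delta$.

By irreducibility of $\pi$, the distribution $\chi\mapsto(\pi(\check\chi)\delta,\delta)$ on $G$ is nonzero. It is right $\bar N$-invariant. We have $G=\bar NP\bar N$, since any two open cells of $G/P$ meet. Hence the distribution is nonzero on $\bar NP$, which proves (b).

(iii) Smooth vectors in $L^1$ of a symmetric space are bounded [KS1]. Hence $L^1(Z)^\infty$ embeds continuously in $L^2(Z)^\infty$. By Fubini's theorem, $\mathcal R_P$ is defined and continuous on $L^1(Z)^\infty$, as in [Ku]. By density, $\mathcal H_P=D\mathcal R_P$ there.

Suppose $D\mathcal R_P\phi=0$. After multiplication by a positive character of $A_I$, each function $\mathcal R_P\phi(g,\cdot)$ is a smooth vector in $L^1$ for the invariant measure of $Z_L$. It is therefore a smooth vector in $L^2$.

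It is annihilated by an element of $\mathcal Z(\mathfrak l)$ whose symbol is a translate of (2.1). For each $\Lambda'$ this symbol is a nonzero polynomial in $\lambda$, so the element acts injectively. Thus $\mathcal R_P\phi=0$, and (iii) follows from (ii). ∎

**Remark 4.2.** In the Plancherel theorem of [De, BS], the kernel of $\mathcal C_I$ is the sum of the series induced from those $\sigma\theta$-stable parabolic subgroups that are not associated to one contained in $P$. Theorem 4.1 with (P2) and (P3) already proves the Cusp Form Theorem for symmetric spaces. If $\mathfrak a_S=0$, only maximal $P$ are needed.

## 5. Twisted discrete series

For general $Z$, the space $Z_I$ need not be induced from $\bar P$, and the orbit $P\cdot w$ need not be open. We show that the twisted discrete series of $Z_I$ are nevertheless visible. Throughout this section we work on $Z_I$ and write $w$ for $w_I$.

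### 5.1. Asymptotics along an orbit

Let $\pi$ be irreducible and unitary, and let $\nu\in\mathfrak a\cap W\operatorname{Im}\Lambda$. Let $T\in\mathfrak a$ satisfy $L_T=L_\nu$.

**Lemma 5.1.** *There is a minimal parabolic subgroup $P_1=MAN_1\subseteq P_T$ such that $\pi^\infty$ is a quotient of a principal series*
$$\operatorname{Ind}_{P_1}^G(\tau\otimes e^\mu)=\operatorname{Ind}_{P_T}^G(\varsigma),\qquad\operatorname{Im}\mu=\nu,\quad\operatorname{Re}\langle\mu,T\rangle=0 .$$

*Proof.* Elements of $\mathfrak a$ that are $W$-conjugate are conjugate under the restricted Weyl group. So Casselman's theorem gives such a quotient, with $\operatorname{Im}\mu=\nu$, for some minimal parabolic subgroup containing $A$.

The standard intertwining operator across a root $\alpha$ is an isomorphism if $\langle\mu,\alpha\rangle\notin\mathbb R$. We may therefore change the positive roots outside $L_\nu$ so that $P_1\subseteq P_T$.

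The Weyl group element in (1.4) fixes $\nu$. Hence it lies in the Weyl group of $L_\nu$ and fixes $T$. This gives $\operatorname{Re}\langle\mu,T\rangle=0$. ∎

Let $\xi:\pi^\infty\to C^\infty(Z_I)$ be a nonzero $G$-map, and lift it to the induced representation. We realize the latter on functions with $f(gp)=\Delta_{P_T}(p)^{-1/2}\varsigma(p)^{-1}f(g)$.

Let $\operatorname{Supp}\xi$ be the set of $z\in Z_I$ for which $eP_T$ lies in the support of the functional $f\mapsto\xi(f)(z)$ on $G/P_T$. This set is closed and $P_T$-invariant.

**Lemma 5.2.** *There are $y\in\operatorname{Supp}\xi$, a vector $f$, and constants $c\ne0$ and $\omega_0\ge0$ such that, for $z_t=\exp(-tT)y$,*
$$\|\varepsilon(z_t)\|^{1/2}\,\xi(f)(z_t)\sim c\,e^{t(\omega_0+i\langle\nu,T\rangle)}\qquad(t\to\infty).\tag{5.1}$$
*Put $\mathfrak h_\infty=\lim\mathfrak h_{z_t}$. If $\omega_0=0$, then there is $\zeta\in\mathfrak h_\infty^\perp\cap\mathfrak l_T$ with*
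$$[\mathfrak h_\infty,\zeta]+(\mathfrak h_\infty^\perp\cap\mathfrak l_T)=\mathfrak h_\infty^\perp.\tag{5.2}$$

*Proof.* **Step 1: choice of $y$.** The stabilizers $G_z$ have finitely many orbits on $G/P_1$ [KS2]. In the support of a nonzero functional $\xi(\cdot)(z)$ on $G/P_T$, choose an orbit that is relatively open. Above it choose an orbit that is open in the support on $G/P_1$. After translation we obtain a point $y$ for which these are the $G_y$-orbits of the base points.

Following Bruhat [Br], consider the transversal symbol of top order at $eP_1$. It is a nonzero $(G_y\cap P_1)$-map from $\tau\otimes e^\mu$, twisted by a real character, to an algebraic representation. Hence $\mu$ is real on the hyperbolic elements of $\mathfrak h_y\cap\mathfrak p_1$.

This algebra is algebraic, so it is spanned by hyperbolic, elliptic and nilpotent elements. The character $\langle\nu,\cdot\rangle$ of $\mathfrak p_1$ vanishes on the last two kinds. It therefore vanishes on all of $\mathfrak h_y\cap\mathfrak p_1$, and so $\mathfrak h_y^\perp$ meets $\nu+\mathfrak n_1$.

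Let $\zeta$ be the $\mathfrak l_T$-component of a point of this intersection. It is the limit of that point under $\operatorname{Ad}(\exp(-tT))$, so $\zeta\in\mathfrak h_\infty^\perp$. Since $L_T=L_\nu$, the map $\operatorname{ad}\zeta$ is invertible on $\mathfrak n_T$ and on $\bar{\mathfrak n}_T$.

**Step 2: comparison of weights.** The algebra $\mathfrak h_\infty$ is graded by $\operatorname{ad}T$. Write $\mathfrak h_\infty=\mathfrak h^-\oplus\mathfrak h^0\oplus\mathfrak h^+$ according to the sign of the weight. Let $\mathfrak s$ be a graded complement of $\mathfrak h^-$ in $\bar{\mathfrak n}_T$.

Let $-\beta_j$ be the weights on $\mathfrak h^-$ and $-\gamma_i$ those on $\mathfrak s$. Then $\sum\beta_j+\sum\gamma_i=2\rho_T$, and the $\gamma_i$ are the weights on $\mathfrak h_\infty^\perp\cap\mathfrak n_T$.

The map $\operatorname{ad}\zeta:\mathfrak h^+\to\mathfrak h_\infty^\perp\cap\mathfrak n_T$ is graded and injective. Therefore
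$$\vartheta:=\operatorname{tr}(\operatorname{ad}T|_{\mathfrak h^+})\le\sum\gamma_i .\tag{5.3}$$
If equality holds, this map is bijective. By dimension, so is $\operatorname{ad}\zeta:\mathfrak h^-\to\mathfrak h_\infty^\perp\cap\bar{\mathfrak n}_T$, and (5.2) follows. Note also that $\|\varepsilon(z_t)\|$ is asymptotic to a positive multiple of $e^{t(\sum\beta_j-\vartheta)}$.

**Step 3: asymptotics.** Choose $e_j\in\mathfrak h_y$ whose lowest weight components $e_j^0$ form a basis of $\mathfrak h^-$. Put $e(x)=\sum x_je_j$ and $e^0(x)=\sum x_je_j^0$. Then $(x,s)\mapsto\exp e(x)\exp s\,P_T$, with $s\in\mathfrak s$, is a chart near $eP_T$.

In this chart the functional $\xi(\cdot)(y)$ is supported on $s=0$. By $G_y$-invariance, for $f$ supported near $eP_T$ it has the form
$$\xi(f)(y)=\int\sum_\alpha\ell_\alpha\Big(\partial_s^\alpha\big[J(x,s)\,f(\exp e(x)\exp s)\big]_{s=0}\Big)\,dx .$$
The sum is finite, $J$ is a smooth positive Jacobian, and the $\ell_\alpha$ are continuous functionals on $\varsigma$, not all zero. Let $m_0\ge0$ be the maximum of $\sum\alpha_i\gamma_i$ over the $\alpha$ with $\ell_\alpha\ne0$.

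Let $f$ be supported in the open cell, with $f|_{\bar N_T}=\varphi\otimes u$ and $\varphi\in C_c^\infty(\bar N_T)$. Its translate by $\exp tT$ is
$$g\mapsto e^{t(\rho_T+i\langle\nu,T\rangle)}f\big(\exp(-tT)\,g\exp(tT)\big).$$
The support of this translate shrinks to $eP_T$. Insert it in the formula, and replace $x_j$ by $e^{-t\beta_j}x_j$. We obtain
$$e^{-t(\rho_T-\sum\beta_j+m_0+i\langle\nu,T\rangle)}\,\xi(f)(z_t)\ \longrightarrow\ J(0,0)\int\sum_{\sum\alpha_i\gamma_i=m_0}\ell_\alpha(u)\,\partial_s^\alpha\varphi(\exp e^0(x)\exp s)\big|_{s=0}\,dx .$$
The limit is nonzero for suitable $\varphi$ and $u$.

To justify the limit we show that $x$ stays bounded on the support of the rescaled integrand. Define $\Phi_t(x)\in\bar N_T$ by
$$\Phi_t(x)P_T=\exp\Big(\sum_je^{-t\beta_j}x_j\operatorname{Ad}(\exp(-tT))e_j\Big)P_T .$$
Then $\Phi_t(x)\to\exp e^0(x)$ locally uniformly. Let $|\cdot|$ denote homogeneous gauges for the dilations $x_j\mapsto e^{t\beta_j}x_j$ and $\bar n\mapsto\exp(-tT)\bar n\exp(tT)$.

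There are $\epsilon,t_0>0$ with $|\Phi_t(x)|\ge\epsilon$ for $|x|=1$ and $t\ge t_0$. By homogeneity, $|\Phi_t(x)|\ge\epsilon|x|$ for $|x|\le e^{t-t_0}$. If the chart is small enough, this covers the whole range of integration, and boundedness follows.

Combining the limit with Step 2 gives (5.1), with
$$\omega_0=m_0+\tfrac12\Big(\sum\gamma_i-\vartheta\Big).$$
By (5.3), $\omega_0\ge0$. If $\omega_0=0$, then equality holds in (5.3), which gives (5.2). ∎

### 5.2. Visibility

**Lemma 5.3.** *Suppose that $\xi$ is a constituent of $L^2(Z_I)_{\rm td}$ with exponent $\lambda$, and that $T$ is rational. Fix $w\in\mathcal W$. Then there are $y_\infty\in\operatorname{Supp}\xi$, $g\in\mathbf G(\mathbb C)$ and $T'\in WT$ such that:*

- *$g\cdot y_\infty=w$;*
- *$\operatorname{Ad}(g)T$ is conjugate to $T'$ under $\mathbf L_Q(\mathbb C)$;*
- *$\langle\nu,T\rangle=-\langle\lambda,T'\rangle$.*

*Proof.* By (5.1) and Lemma 1.1(ii), we have $\omega_0=0$. Moreover, in any decomposition $z_t=\omega(t)\exp(x(t))w'$ as in (1.2), $x(t)$ is bounded modulo $\mathfrak a_I$.

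The curve $z_t$ is semi-algebraic in $e^t$. We may take $\Omega$ semi-algebraic, and choose $\omega(t)$ and $\exp x(t)$ semi-algebraically, with $w'$ constant for large $t$. Then $\omega(t)$ converges, and $x(t)+tx_1$ converges for some $x_1\in\mathfrak a_I$.

Hence $z_t\cdot\exp(tx_1)$ converges to a point $y_\infty$. It lies in $\operatorname{Supp}\xi$, its stabilizer has Lie algebra $\mathfrak h_\infty$, and
$$\exp(tT)\cdot y_\infty=y_\infty\cdot\exp(tx_1).\tag{5.4}$$
Comparing the phase in (5.1) with the exponent of $\xi$ gives $\langle\nu,T\rangle=-\langle\lambda,x_1\rangle$.

We now compare two Zariski dense subsets of the complex cotangent bundle of $Z_I$. By (5.2), the $\mathbf G(\mathbb C)$-translates of the covectors in $(\mathfrak h_\infty^\perp\cap\mathfrak l_T)_{\mathbb C}$ at $y_\infty$ are dense.

For the second subset, note that $\rho\perp\mathfrak l_H$. By (1.1), $\mathfrak h_w^\perp$ contains some $\zeta_0\in\rho+\mathfrak u$, and $\operatorname{ad}\zeta_0$ is invertible on $\mathfrak g/\mathfrak q$. Since $\mathfrak h_w$ maps onto $\mathfrak g/\mathfrak q$,
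$$[\mathfrak h_w,\zeta_0]+(\mathfrak h_w^\perp\cap\mathfrak q)=\mathfrak h_w^\perp .$$
So the translates of those covectors in $(\mathfrak h_w^\perp\cap\mathfrak q)_{\mathbb C}$ at $w$ that act invertibly on $(\mathfrak g/\mathfrak q)_{\mathbb C}$ are dense too.

Both sets are constructible, so they meet. Thus there are $g$ with $g\cdot y_\infty=w$ and $\zeta'\in\mathfrak l_{T,\mathbb C}$ such that $\operatorname{Ad}(g)\zeta'$ lies in $\mathfrak q_{\mathbb C}$ and acts invertibly on $(\mathfrak g/\mathfrak q)_{\mathbb C}$. The element $\operatorname{Ad}(g)T$ commutes with $\operatorname{Ad}(g)\zeta'$, and therefore lies in $\mathfrak q_{\mathbb C}$.

By (5.4), $\operatorname{Ad}(g)T-x_1\in\mathfrak h_{w,\mathbb C}$. By (1.1), it follows that $\operatorname{Ad}(g)T\in x_1+\mathfrak l_{H,\mathbb C}$. Conjugate $\operatorname{Ad}(g)T$ under $\mathbf L_Q(\mathbb C)$ to an element $T'\in WT$. Since $\mathfrak a_Z$ is central in $\mathfrak l_Q$ and orthogonal to $\mathfrak l_H$, we get $\langle\lambda,T'\rangle=\langle\lambda,x_1\rangle$. ∎

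**Proposition 5.4.** *Almost every constituent of $L^2(Z_I)_{\rm td}$ is visible.*

*Proof.* For $X'\in WX\setminus\{X\}$ we have $\langle X,X-X'\rangle>0$. Hence almost every exponent $\lambda$ is nonzero and satisfies
$$\langle\lambda,X'\rangle\ne\langle\lambda,X\rangle\qquad(X'\in WX\setminus\{X\}).\tag{5.5}$$
Applying (5.5) to reflections shows that $L_\lambda=L_X=L$.

Lemma 5.3 gives $\langle\nu,T\rangle\le|\lambda||T|$ for all rational $T$ with $L_T=L_\nu$. Letting $T\to\nu$, we get $|\nu|\le|\lambda|$. By (P1), $\lambda$ is a projection of an element of $-W\nu$. So $\lambda\in-W\nu$, and we may take $\nu=-\lambda$.

We now apply the preceding lemmas with $T=X$, so that $P_T=\bar P$. By Lemma 5.1, $\langle\Lambda,Y\rangle=i\langle\lambda,X\rangle=\kappa$. By (5.5), condition (a) holds.

In Lemma 5.3 we get $\langle\lambda,T'\rangle=\langle\lambda,X\rangle$, so $T'=X$. As $X$ is central in $\mathfrak l_Q$, this gives $\operatorname{Ad}(g)X=X$. Thus $y_\infty$ is a real point of $\mathbf L\cdot w$.

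The algebra $\mathfrak h_w$ is stable under $\operatorname{ad}X$, so (1.1) gives $(\mathfrak q\cap\mathfrak l)+(\mathfrak h_w\cap\mathfrak l)=\mathfrak l$. Hence $(\mathbf Q\cap\mathbf L)\cdot w$ is Zariski open in $\mathbf L\cdot w$, and the Zariski dense set $L\cdot y_\infty$ meets it. By Section 1.1, its real points lie in $(U\cap L)MA\cdot\mathcal W$. Since $\operatorname{Supp}\xi$ is $L$-invariant, it contains a point $w'\in\mathcal W$.

For $u$ in the space of $\varsigma$, let $\delta_u\in\pi^{-\infty}$ be the image of the Dirac distribution at $e\bar P$ with value $u$. It is $\bar N$-fixed and satisfies $\tilde Y\delta_u=\kappa\delta_u$.

Let $\chi$ range over functions supported near $e$. The corresponding convolutions of these Dirac distributions span a dense subspace of the sections supported near $e\bar P$. Since $w'\in\operatorname{Supp}\xi$, we have $\xi(\pi(\check\chi)\delta_u)(w')\ne0$ for some such $\chi$ and some $u$. This is (b). ∎

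## 6. Cusp forms

For each $I\subseteq S$ with $\mathfrak a_I\ne0$, fix $X$ as in Section 3.1, and write $\mathcal H_{I,w}$ for the resulting transforms. We call $\phi\in L^2(Z)^\infty$ a *cusp form* if $\mathcal H_{I,w}\phi=0$ for all such $I$ and all $w\in\mathcal W$. Together with Theorem 3.2, the following result is the Cusp Form Theorem.

**Theorem 6.1.** *The space of cusp forms equals $L^2(Z)^\infty\cap L^2(Z)_{\rm disc}$.*

*Proof.* Let $\phi\ne0$ be a smooth vector in the discrete part. Then $\mathfrak a_S=0$, and $\mathcal C_I\phi=0$ for all $I\subsetneq S$ by (P3). By Proposition 3.3, $\phi$ is a cusp form.

Conversely, let $\phi\ne0$ be a cusp form. Choose $I$ minimal with $\mathcal C_I\phi\ne0$, which is possible since $\mathcal C_S=1$. By (P2) and (P3), $\mathcal C_I\phi\in L^2(Z_I)_{\rm td}$.

Suppose $\mathfrak a_I\ne0$. By Proposition 3.3, $\mathcal C_I\phi$ is annihilated by all $\mathcal H_{w_I}$. Propositions 3.4 and 5.4 then give $\mathcal C_I\phi=0$, a contradiction. Hence $\mathfrak a_I=0$ and $I=S$. By (P3), $\phi\in L^2(Z)_{\rm disc}$. ∎

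In particular, the space of cusp forms does not depend on the choice of the elements $X$. For the group case, its intersection with the Schwartz space is Harish-Chandra's space of cusp forms.
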